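\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\title{Eigenvalue distribution for elliptic operators with small
random potentials, without a symmetry assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\ekv}[2]{\begin{equation}\label{#1}#2\end{equation}}
\newcommand{\no}[1]{(\ref{#1})}
\newcommand{\C}{{\bf C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
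\begin{document}
\maketitle

\begin{abstract}
Sj\"ostrand proved Weyl asymptotics for non-self-adjoint elliptic
operators with a small random potential on a compact manifold, provided
that the operator equals its transpose. We find the limiting eigenvalue
distribution without this hypothesis, for Gaussian potentials. It is
given by a convex variational problem, and we characterize the symbols
for which it is the Weyl law.

\medskip\centerline{\bf R\'esum\'e}
Nous d\'eterminons, sans hypoth\`ese de sym\'etrie, la r\'epartition
limite des valeurs propres d'un op\'erateur elliptique perturb\'e par un
petit potentiel gaussien, et nous caract\'erisons les symboles pour
lesquels c'est la loi de Weyl.
\end{abstract}

\tableofcontents

\section{Introduction}\label{int}

Our starting point is Theorem 1.1 of Sj\"ostrand \cite{Sj2}. It says that
a small random potential makes the eigenvalues of a semi-classical
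elliptic operator $P$ on a compact manifold obey the Weyl law, if $P$
equals its transpose $P^t$. That result followed work of Hager \cite{Ha}
in dimension one, of Hager and Sj\"ostrand \cite{HaSj} on
non-multiplicative perturbations, and of Sj\"ostrand \cite{Sj1} on
${\bf R}^n$. The hypothesis $P^t=P$ is kept in the later results on large
eigenvalues \cite{BoSj} and, recently, on quantized tori \cite{Be}. It
cannot just be dropped, since the Weyl law fails for $hD+b(x)$ on the
circle (\cite{Sj2}, Remark 1.3). The purpose of this paper is to find the
law that holds for every $P$.

Let $X$ be a compact connected smooth manifold of dimension $n$, with a
smooth positive density $dx$. In local coordinates, let
\ekv{int.1}{P=\sum_{|\alpha|\le m}a_\alpha(x;h)(hD)^\alpha,\qquad
a_\alpha=a_\alpha^0(x)+\cO(h)\hbox{ in }C^\infty,}
where $m\ge1$ and $a_\alpha=a^0_\alpha$ for $|\alpha|=m$. Put
$p=\sum a_\alpha^0\xi^\alpha$, $\Sigma=p(T^*X)$, and let $p_m$ be the part
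of $p$ of degree $m$. Our only assumptions are
\ekv{int.2}{|p_m(x,\xi)|\ge|\xi|^m/C,\qquad p_m(T^*X)\ne\C.}
They force $m$ to be even when $n\ge2$, since an odd map from a circle to
$\C\setminus0$ has non-zero winding number.

Let $e_k$ be an orthonormal basis of eigenfunctions, with eigenvalues
$\mu_k^2>0$, of a fixed positive elliptic differential operator of order
2. As in \cite{BoSj}, the potential is an $h$-independent Gaussian series,
\ekv{int.3}{q_\omega=\sum_k\sigma_k\alpha_k(\omega)e_k,\qquad
\mu_k^{-s}/C\le\sigma_k\le C\mu_k^{-s'}.}
Here the $\alpha_k$ are independent standard complex Gaussians,
$s\ge s'>n$, and $s$ is an integer. We study
$P_\delta=P+\delta q_\omega$. Eigenvalues are counted with algebraic
multiplicity.

For $z\in\C$ and $\eta\in T_x^*X$, introduce the Ronkin function
\ekv{int.4}{\cR_z(x,\eta)=\int_{T^*_xX}\big(\ln|p(x,\xi+i\eta)-z|
-\ln|p(x,\xi)-z|\big)\,d\xi,}
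where we integrate first along the lines parallel to $\eta$. It is finite
and convex in $\eta$ (Section \ref{ro}). Put
\ekv{int.5}{I_z(\phi)=\int_X\cR_z(x,d\phi(x))\,dx,\qquad
\Upsilon(z)=\inf_{\phi\in C^\infty(X;{\bf R})}I_z(\phi)\le0,}
\ekv{int.6}{\nu=p_*(dxd\xi)+\frac1{2\pi}\Delta\Upsilon.}
The first term of $\nu$ is the Weyl measure. We can now state the main
result.

\begin{theo}\label{int1}
Assume \no{int.1}--\no{int.3}. Then $\Upsilon$ is continuous and $\nu$ is
a positive measure supported in $\Sigma$. There is $c=c(n,m)>0$ such that
for every $\Gamma\Subset\C$ with Lipschitz boundary the following holds
with some $C>0$. Let $0<h,r\le1/C$, $0<\widetilde\epsilon\le1$, and
\ekv{int.7}{\exp(-h^{-c})\le\delta\le1/C,\qquad\epsilon_0=(h+\delta)^c.}
Then with probability $\ge1-Ce^{-\widetilde\epsilon/(C\epsilon_0)}$,
\ekv{int.8}{\Big|\#(\sigma(P_\delta)\cap\Gamma)
-\frac{\nu(\Gamma)}{(2\pi h)^n}\Big|\le\frac C{h^n}
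\Big(\frac{\widetilde\epsilon}r+\nu(\partial\Gamma+D(0,r))\Big).}
\end{theo}

The symbols that give the Weyl law can be described exactly. We write
$\{a,b\}=a'_\xi\cdot b'_x-a'_x\cdot b'_\xi$.

\begin{theo}\label{int2}
Let $\Omega\subset\C$ be open, connected and not contained in $\Sigma$.
Then $\nu=p_*(dxd\xi)$ in $\Omega$ if and only if
\ekv{int.9}{\int_{T_x^*X}f(p)\,\{\Re p,\Im p\}\,d\xi=0
\quad\hbox{for all }x\in X,\ f\in C_0^\infty(\Omega).}
\end{theo}

\begin{remark}\label{int3}\rm
a) If $p$ is even in $\xi$, then $\cR_z$ is even and convex, hence
$\ge0$, and $\Upsilon=0$. Since $\cR_z$ is unchanged by real translations
in $\xi$, the same holds for $p(x,\xi-b(x))$, where $b$ is a real 1-form.
In particular the Weyl law holds for magnetic Schr\"odinger operators with
complex electric potentials.

b) Let $P=-h^2\Delta+hb\cdot\nabla$ with $b$ a real vector field. Then
$\{\Re p,\Im p\}=2\langle\nabla_\xi b,\xi\rangle$. Averaging over the
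orthogonal maps that fix $b(x)$, we see that the Weyl law holds in all of
$\C$ precisely when $\dv b=0$ and $b\cdot\nabla|b|^2=0$.

c) For $P=hD+b(x)$ on ${\bf R}/2\pi{\bf Z}$, formula \no{ro.1} gives
$\Upsilon(z)=\pi|\int\Im(b-z)dx|-\pi\int|\Im(b-z)|dx$. So $\nu$ is $2\pi$
times the length measure on the line $\Im z=\frac1{2\pi}\int\Im b\,dx$,
which accounts for the counterexample above.
\end{remark}

We also obtain the leading term in the almost sure Weyl law of
\cite{BoSj}, for the potentials \no{int.3}, with no symmetry.

\begin{cor}\label{int4}
Let $P^0$ be an $h$-independent differential operator of even order $m$
with smooth coefficients, satisfying \no{int.2}. Let $\Gamma$ be a sector
of the unit disc with $\vol p_m^{-1}(\partial\Gamma)=0$. Then almost
surely,
$$\#(\sigma(P^0+q_\omega)\cap t\Gamma)=(2\pi)^{-n}t^{n/m}
\big(\vol p_m^{-1}(\Gamma)+o(1)\big),\quad t\to+\infty.$$
\end{cor}

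In the symmetric case the method gives explicit exponents. Following
\cite{Sj2}, consider for $\kappa\in]0,1]$ the condition
\ekv{int.10}{\vol\{(x,\xi);\,|p(x,\xi)-z|^2\le t\}=\cO(t^\kappa),\quad
0\le t\ll1,}
which always holds with $\kappa=1/(2m)$.

\begin{theo}\label{int5}
Assume in addition that $P^t=P$ and that \no{int.10} holds uniformly for
$z$ near $\partial\Gamma$. Then Theorem \ref{int1} holds with \no{int.7}
replaced by $0<\delta\le h^3$, $\epsilon_0=h^\kappa\ln(1/\delta)$.
\end{theo}

For couplings that are powers of $h$, this gives
$\epsilon_0\asymp h^\kappa\ln\frac1h$, where \cite{Sj2} has
$(h^\kappa+h^n\ln\frac1h)(\ln\frac1h)^2$.

\begin{remark}\label{int6}\rm
The potentials of \cite{Sj2} are cut off at an $h$-dependent frequency and
need not be Gaussian. Our proof uses all frequencies, and we do not prove
the theorems for that truncated model. The exponent $c$ is small, and we
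do not know whether Theorem \ref{int1} has an analogue in the whole range
$\ln(1/\delta)=o(1/h)$.
\end{remark}

As in \cite{Sj1,Sj2}, we bound a determinant from above for all small
potentials and from below for one of them, and conclude by
subharmonicity. The two bounds are obtained differently here. Potentials
commute with the weights $e^{\phi/h}$, so every $\phi$ gives an upper
bound (Section \ref{up}). To show that there is no other obstruction, we
sample the Green kernel on a grid and compare its principal minors with
its best diagonal rescaling (Sections \ref{ma}, \ref{sa}). This comparison
uses Gurvits' capacity argument for stable polynomials \cite{Gu}, in the
form of Anari--Oveis Gharan \cite{AnOv} and Straszak--Vishnoi
\cite{StVi}. The resulting weight has no a priori regularity, and in
Section \ref{lo} we show by convexity that it does no better than the
smooth ones. The minimum of a Ronkin function was proposed as a spectral
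potential in the physics literature, by Wang, Song and Wang \cite{WSW} for
lattice operators with constant coefficients, and in \cite{XWDY} for
piecewise constant coefficients on a ring.

\section{The Ronkin function}\label{ro}

We fix a Riemannian metric with volume density $dx$ and distance $d(x,y)$,
and use charts in which $dx$ is Lebesgue measure. After multiplying $P$ by
a unimodular constant, we may assume that $p_m$ omits $]-\infty,0[$. All
estimates are uniform for $z$ in a bounded set. We write $\|\cdot\|_t$ for
$L^t$ norms, $n'=n/(n-1)\in]1,\infty]$,
$\langle\eta\rangle=(1+|\eta|^2)^{1/2}$ and
$[\phi]=\|\langle d\phi\rangle\|_n$. Weights $\phi$ are always real.

For $\xi'\perp\eta$, let $y_1,\dots,y_m$ be the imaginary parts of the
roots of $t\mapsto p(x,\xi'+t\eta/|\eta|)-z$. Integration in $t$ gives
\ekv{ro.1}{\cR_z(x,\eta)=\pi\int_{\eta^\perp}\sum_j
\big(\big||\eta|-y_j\big|-|y_j|\big)\,d\xi'.}
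For bounded $\xi'$ the sum is $m|\eta|+\cO(1)$. For large $\xi'$ we have
$|y_j|\asymp|\xi'|$, and half of the $y_j$ are positive because
$\arg(p-z)$ has zero increment along the line. The sum is then
$2\sum_{y_j>0}(|\eta|-y_j)_+$. Hence
\ekv{ro.2}{|\eta|^n/C-C\le\cR_z(x,\eta)\le C\langle\eta\rangle^n.}

Fix a smooth non-increasing function $\chi$, equal to 1 on $[0,1]$ and to
0 on $[4,\infty[$, and put $g(t)=\frac12\int_t^\infty\chi(t')dt'/t'$. For
$\beta>0$ let
$$a=\frac{p(x,\xi+i\eta)-z}\beta,\quad w=\ln|\beta a|+g(|a|^2),\quad
\cR^\beta_z=\cR_z+\int g(|a|^2)\,d\xi.$$
The function $w$ is smooth. It is plurisubharmonic in $\xi+i\eta$, being a
convex non-decreasing function of $\ln|a|$. Let $\vartheta$ be a smooth
function equal to the principal argument of $a$ for large $\xi$. If $m$ is
odd, so that $X$ is a circle, we add the constant $\pm\pi$ for large
negative $\xi$, chosen so that in all cases $\vartheta$ has the same limit
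at both ends of every line in $T_x^*X$. Define
\ekv{ro.3}{J(x,\eta,\beta)=\int(\partial_\xi\vartheta+\partial_\eta w)d\xi
=\int\Big(\partial_\xi\vartheta-(1-\chi(|a|^2))\,
\Im\frac{\partial_\xi a}a\Big)d\xi.}
By the Cauchy--Riemann equations, both the integrand and
$\partial_\eta\vartheta-\partial_\xi w$ vanish for large $\xi$. Thus
$\partial_\eta J=\int(w''_{\xi\xi}+w''_{\eta\eta})d\xi$ is symmetric and
$\ge0$, so $J$ is the gradient of a convex function. In
$\int_0^1J(x,t\eta,\beta)\cdot\eta\,dt$, the term with $\vartheta$
integrates to zero on each line parallel to $\eta$, and what remains is
$\cR_z^\beta(x,\eta)-\cR_z^\beta(x,0)$. Therefore $\cR_z^\beta$ is convex,
and
\ekv{ro.4}{\partial_\eta\cR_z^\beta=J,\qquad
\beta\partial_\beta\cR^\beta_z=\int\chi(|a|^2)\,d\xi.}

Now substitute $\eta=d\phi(x)$ and $\beta=\beta(x)$. The 1-form
$d\vartheta-(1-\chi(|a|^2))\,d\arg a$ on $T^*X$ has compact support, and
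its differential is $d\chi(|a|^2)\wedge d\arg a$. Contract this identity
with the Poisson tensor and integrate in $\xi$. Since
$\{|a|^2,\arg a\}=\frac1i\{\bar a,a\}$, we get
\ekv{ro.5}{\int\chi'(|a|^2)\frac1i\{\bar a,a\}\,d\xi
=-\dv\big(J(x,d\phi(x),\beta(x))\big).}

Let $\beta=\tau\lambda^m$ with $0<\tau\le1$ and
$\lambda\ge\langle\eta\rangle$. As a function of $\xi/\lambda$, $\tau a$
is a polynomial with leading part $p_m$, whose coefficients are smooth in
$(x,z,\eta/\lambda,1/\lambda)$. For $t\le2$ it has modulus $\le t$ on a
set of volume $\cO(t^{1/m})$. Consequently,
\ekv{ro.6}{\int(g+\chi)(|a|^2)\,d\xi\le C\tau^{1/m}\lambda^n,}
\ekv{ro.7}{J(x,\eta,\tau\lambda^m)=\lambda^{n-1}
j_\tau(x,z,\eta/\lambda,1/\lambda),\qquad
\partial^\alpha j_\tau=\cO(\tau^{-1-|\alpha|}).}
In particular $\cR_z=\lim_{\beta\to0}\cR_z^\beta$ is convex. We shall use
the notation
$$\beta[\phi]=\tau\langle d\phi\rangle^m,\qquad
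J[\phi]=J(x,d\phi,\beta[\phi]).$$

We need a mollifier on $X$. Let $V_1,\dots,V_d$ be vector fields spanning
every tangent space, and put $\Theta_y=\exp(\sum y_jV_j)$. Let
${\bf E}_y$ denote the average with respect to a fixed smooth probability
density on the unit ball of ${\bf R}^d$, rescaled to $|y|\le\tau^3$. For
functions $u$ and vector fields $V$, put
$$\cA u={\bf E}_y(u\circ\Theta_y),\qquad\cA^*V={\bf E}_y(\Theta_{y*}V),$$
where $\Theta_{y*}$ is defined by
$\int\Theta_{y*}V\cdot du\,dx=\int V\cdot d(u\circ\Theta_y)\,dx$. Both
operators are uniformly bounded on every $L^t$. They are
$\cO(\tau^{-3(n+j)})$ from $L^1$ to $C^j$, since $y\mapsto\Theta_y(x)$ is
a submersion.

\begin{lemma}\label{ro1}
For $\tau$ small and $|y|,|z'-z|\le\tau^3$,
\ekv{ro.8}{|I_{z'}(\phi\circ\Theta_y)-I_z(\phi)|\le C\tau^{1/m}[\phi]^n,}
\ekv{ro.9}{\|J[\phi\circ\Theta_y^{-1}]-\Theta_{y*}J[\phi]\|_{n'}
\le C\tau[\phi]^{n-1}.}
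Moreover $|\Upsilon(z')-\Upsilon(z)|\le C\tau^{1/m}$, and there is a
weight $\phi_\tau$ with
\ekv{ro.10}{I_z(\phi_\tau)\le\Upsilon(z)+C\tau^{1/m},\quad[\phi_\tau]\le C,
\quad\|\phi_\tau\|_{C^j}\le C_j\tau^{-3(n+j)}.}
\end{lemma}
\begin{proof}
By \no{ro.4} and \no{ro.6},
$$\cR_z(x,\eta)=\int_0^1J(x,t\eta,\tau\langle\eta\rangle^m)\cdot\eta\,dt
+\cO(\tau^{1/m}\langle\eta\rangle^n).$$
The lift of $\Theta_y$ to $T^*X$ moves $x$ by $\cO(\tau^3)$ and $\eta$ by
$\cO(\tau^3|\eta|)$, so \no{ro.7} gives \no{ro.8} and \no{ro.9}. By
\no{ro.2}, the infimum in \no{int.5} can be restricted to $[\phi]\le C$,
and the estimate for $\Upsilon$ follows. Choose such a $\phi$ with mean
zero and $I_z(\phi)\le\Upsilon(z)+\tau$, and put $\phi_\tau=\cA\phi$. By
convexity $I_z(\phi_\tau)\le{\bf E}_yI_z(\phi\circ\Theta_y)$, and we get
\no{ro.10}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{int2}.}
Let $p_t=p(x,\xi+it\,d\phi)$. For constant $\beta$, \no{ro.4} and
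\no{ro.5} give
$$\frac d{dt}\int\cR_z^\beta(x,t\,d\phi)dx=\iint\phi\,\frac2{\beta^2}
\chi'\Big(\frac{|p_t-z|^2}{\beta^2}\Big)\{\Re p_t,\Im p_t\}\,dxd\xi.$$
Integrate against $f\in C_0^\infty(\C)$ with respect to Lebesgue measure
$L(dz)$, and let $\beta\to0$. The convergence is locally uniform in $t$,
so
$$\frac d{dt}\int f(z)I_z(t\phi)L(dz)
=-2\pi\iint\phi\,f(p_t)\{\Re p_t,\Im p_t\}\,dxd\xi.$$
For $f\ge0$ the function being differentiated is convex and vanishes at
$t=0$. It is therefore non-negative if and only if its derivative at 0
vanishes. Thus, for any open set $\Omega$, \no{int.9} is equivalent to
$\Upsilon=0$ in $\Omega$. In particular $\Upsilon=0$ outside the closed
set $\Sigma$. Finally, if $\Omega$ is as in the theorem and $\Upsilon$ is
harmonic there, it vanishes on $\Omega\setminus\Sigma$ and hence on
$\Omega$.\hfill$\Box$

\section{Determinants and functional calculus}\label{fu}

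Let $\Omega$ be a disc, not contained in $\Sigma$, with
$\Gamma\Subset\Omega$. Let $\Omega'$ be the concentric disc of ten times
the radius. As in \cite{Sj2}, Section 3, there is a symbol
$\widetilde p$, equal to $p$ outside a compact set, that omits
$\overline{\Omega'}$. Let $K$ be a quantization of $\widetilde p-p$, of
order $-\infty$. For $z\in\Omega'$ and bounded potentials $q$ with
$\|q\|_\infty\ll1$, put
$$A=P-z,\qquad\widetilde G=(A+K)^{-1},\qquad
F(z,q)=\det\big((A+q)(A+K+q)^{-1}\big).$$
Here $\widetilde G$ is an $h$-pseudodifferential operator of order $-m$,
and the zeros of $F(\cdot,q)$ are the eigenvalues of $P+q$, with
multiplicity. Let
$$U_0(z)=\iint\ln\Big|\frac{p-z}{\widetilde p-z}\Big|dxd\xi,\qquad
U=U_0+\Upsilon.$$
Then $\Delta U=2\pi\nu$ in $\Omega'$, and $U$ is H\"older continuous by
\no{ro.6} and Lemma \ref{ro1}. Whenever $G=A^{-1}$ appears, we assume that
$z\notin\sigma(P)$. For an operator $T$ we write
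$T_\phi=e^{\phi/h}Te^{-\phi/h}$.

If $T$ is compact, with singular values $s_1\ge s_2\ge\dots$, put
$\Phi(T)=\sum g(s_j^{-2})$. This is an average of $\sum\ln_+(ts_j)$ over
$1\le t\le2$. Put also
$$\Pi_+(T)=\frac{TT^*}{1+TT^*},\qquad\Pi_-(T)=\frac{T^*T}{1+T^*T},\qquad
\pi_\pm(T)=\chi\Big(\frac{1-\Pi_\pm}{\Pi_\pm}\Big),$$
with $g(\infty)=\chi(\infty)=0$. The orthogonal projection onto the graph
of $T$ has diagonal blocks $1-\Pi_-$ and $\Pi_+$. For $T=B^{-1}$ we have
$\pi_+=\chi(B^*B)$ and $\pi_-=\chi(BB^*)$. If $b_\pm$ are bounded real
functions, first order perturbation theory gives
\ekv{fu.1}{\frac d{dt}\Big|_{t=0}\Phi(e^{tb_+}Te^{-tb_-})
=\tr(b_+\pi_+)-\tr(b_-\pi_-).}

We shall use Proposition 4.6, Remark 4.7 and Proposition 4.8 of
\cite{Sj2}, which do not involve the symmetry of $P$. Let
$S=(\widetilde GA)^*\widetilde GA$, assume \no{int.10}, and let
$h\le\alpha\ll1$. Then $S$ has $\cO(\alpha^\kappa h^{-n})$ eigenvalues in
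$[0,\alpha]$, and
$$\ln\det(S+\alpha\chi(S/\alpha))=(2\pi h)^{-n}
\big(2U_0(z)+\cO(\alpha^\kappa)\big),$$
with an extra factor $\ln\frac1\alpha$ in the remainder when $\kappa=1$.
Since $(\widetilde GA)^{-1}=1+GK$ and $G=(1+GK)\widetilde G$, the large
singular values of $(\widetilde GA)^{-1}$ and of $G$ are comparable. So for
$\sqrt h\le\tau\ll1$, the sum $\Phi(\tau G)$ has
$\cO(\tau^{2\kappa}h^{-n})$ non-zero terms, and comparing term by term we
get
\ekv{fu.2}{(2\pi h)^n\big(\ln|F(z,0)|+\Phi(\tau G)\big)
=U_0(z)+\cO(\tau^{2\kappa}),}
again with a logarithm when $\kappa=1$. Except in the proof of Theorem
\ref{int5}, we take $2\kappa=1/m$.

Let $\epsilon>0$ be small. We call a quantity {\em moderate} if it is
$\cO(h^{-C\epsilon})$ with $C$ depending only on $n,m$. A smooth function
is moderate if each of its derivatives is, where $C$ may also depend on
the order. Only finitely many such exponents $C$ will matter, and none of
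them depends on $\epsilon$. We fix $\epsilon=\epsilon(n,m)$ so small that
all the moderate quantities used below are $\cO(h^{-1/4})$.

\begin{lemma}\label{fu1}
Let $B=\sum_{|\alpha|\le m'}(b_\alpha+hb'_\alpha)(hD)^\alpha$ be
classically elliptic, with $b_\alpha$, $b'_\alpha$ and the inverse of the
ellipticity constant moderate, and put $b=\sum b_\alpha\xi^\alpha$. Let
$f=\chi$, or let $f(t)=(1+t)^{-1}$ and $m'>n$. Then in local coordinates
\begin{align*}
(2\pi h)^nf(B^*B)(x,y)&=\int e^{i(x-y)\cdot\xi/h}f(|b(x,\xi)|^2)\,d\xi
+\cO(h^{1/2}),\\
\frac{(2\pi h)^n}h\big(f(B^*B)-f(BB^*)\big)(x,x)&=
\int f'(|b|^2)\frac1i\{\bar b,b\}\,d\xi+\cO(h^{1/2}).
\end{align*}
\end{lemma}
\begin{proof}
We use the standard resolvent parametrix and functional calculus
(\cite{DiSj}, Chapter 8). If $S$ has the symbol $s_0+hs_1+\cO(h^2)$, then
$f(S)$ has the symbol $f(s_0)+h(f'(s_0)s_1+t_1)+\cO(h^2)$, where $t_1$
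depends only on $s_0$ and $f$. The symbols of $B^*B$ and $BB^*$ both have
$s_0=|b|^2$, and they differ by $\frac hi\{\bar b,b\}+\cO(h^2)$. This gives
both formulas with remainders $\cO(h)$ when the data are bounded. The
parametrix is needed only to a fixed finite order. Its terms and its
remainder are bounded by polynomials in finitely many seminorms of the
coefficients, the inverse ellipticity constant, and the inverse distance
from the spectral parameter to $[0,\infty[$. For moderate data the
remainders are therefore $h$ times moderate quantities.
\end{proof}

Let $\phi$, $\beta>0$ and $1/\beta$ be moderate functions. We apply the
lemma to $B=\beta^{-1}A_\phi$, for which $b=a$. By \no{ro.5}, the
operators $\pi_\pm=\pi_\pm(G_\phi\beta)$ satisfy
\ekv{fu.3}{\begin{aligned}
(2\pi h)^n\pi_\pm(x,x)&=\int\chi(|a|^2)\,d\xi+\cO(h^{1/2}),\\
(2\pi h)^nh^{-1}(\pi_+-\pi_-)(x,x)&=-\dv J(x,d\phi,\beta)+\cO(h^{1/2}).
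\end{aligned}}

\begin{prop}\label{fu2}
If $h^\epsilon\le\tau\ll1$ and $\phi$ is moderate, then
$$(2\pi h)^n\big(\ln|F(z,0)|+\Phi(G_\phi\beta[\phi])\big)
=U_0(z)+I_z(\phi)+\cO(\tau^{1/m}[\phi]^n).$$
\end{prop}
\begin{proof}
Put $\beta_t=\beta[t\phi]$. Use \no{fu.1} with $b_+=\phi/h$ and
$b_-=\phi/h-\partial_t\ln\beta_t$, and then \no{fu.3}, \no{ro.4}:
$$(2\pi h)^n\frac d{dt}\Phi(G_{t\phi}\beta_t)
=\frac d{dt}\int\cR_z^{\beta_t}(x,t\,d\phi)\,dx+\cO(h^{1/4}).$$
Integrate over $[0,1]$ and apply \no{fu.2} and \no{ro.6}.
\end{proof}

Since $\beta[\phi]\ge\tau$, the weight of Lemma \ref{ro1} satisfies
\ekv{fu.4}{(2\pi h)^n\big(\ln|F(z,0)|+\Phi(\tau G_{\phi_\tau})\big)
\le U(z)+C\tau^{1/m}.}

\section{Upper bounds}\label{up}

We need a parametrix that stays bounded after conjugation. Since
$\widetilde G$ has order $\le-1$, its kernel satisfies
\ekv{up.1}{|\partial^\alpha_{x,y}\widetilde G(x,y)|\le
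C_\alpha h^{-1/2}d(x,y)^{\frac12-n-|\alpha|},\qquad0<d(x,y)\le h.}
For $0<\ell\le h$, let $E=E^\ell$ have the kernel
$\chi(4d(x,y)^2/\ell^2)\widetilde G(x,y)$, and write
$$AE=1+Y,\qquad EA=1+Y'.$$
The kernels of $Y,Y'$ are supported in $d(x,y)\le\ell$. From
$Y=-K\widetilde G-A(\widetilde G-E)$ and its analogue for $Y'$, we see that
they are smooth, with derivatives $\cO((h/\ell)^m\ell^{-n-|\alpha|})$.
Schur's lemma, and a partition of unity into $\cO(\ell^{-n})$ pieces, give
\ekv{up.2}{\|E_\phi\|\le C,\qquad
\|Y_\phi\|_{\rm tr}\le C(h/\ell)^m\ell^{-n},}
provided that $\partial^\alpha\phi=\cO(h\ell^{-|\alpha|})$ for
$\alpha\ne0$. The same trace norm bound holds for
$\widetilde G-E=-\widetilde G(Y+KE)$. Moreover,
\ekv{up.3}{H:=G-E=-GY=-Y'G=Y'GY-EY.}
We have $F(z,q)/F(z,0)=\det((1+q\widetilde G)^{-1}(1+qG))$. Inserting the
factor $1+qE$ and its inverse, we get
\ekv{up.4}{\ln\Big|\frac{F(z,q)}{F(z,0)}\Big|=\ln|D(q)|
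+\cO\big(\|q\|_\infty(h/\ell)^m\ell^{-n}\big),}
where
$$D(q)=\det(1+(1+qE)^{-1}qH).$$
In $D(q)$ we may replace $E$ and $H$ by $E_\phi$ and
$H_\phi=-G_\phi Y_\phi$. We then use Horn's inequality for the singular
values of a product, together with $1+tt'\le\max(1,\tau t)(1+t'/\tau)$.
For $0<\tau\le1$ this gives
\ekv{up.5}{\ln|F(z,q)|\le\ln|F(z,0)|+\Phi(\tau G_\phi)
+C\tau^{-1}\|q\|_\infty(h/\ell)^m\ell^{-n}.}

\begin{prop}\label{up1}
For $h\le\gamma\ll1$, $\|q\|_\infty\le\gamma$ and $z\in\Omega'$,
$$(2\pi h)^n\ln|F(z,q)|\le U(z)+C\gamma^{\epsilon/m}.$$
\end{prop}
\begin{proof}
Take $\tau=\gamma^\epsilon$, $\phi=\phi_\tau$, $\ell=h\tau^{3n+3}$ in
\no{up.5} and use \no{fu.4}. The last term in \no{up.5} is
$\cO(\tau h^{-n})$ when $\epsilon$ is small. The estimate extends to
$z\in\sigma(P)$ by continuity.
\end{proof}

\section{Some matrix inequalities}\label{ma}

We write $|T|^2=T^*T$, and give the empty minor the value 1.

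\begin{lemma}\label{ma1}
Let $M$ be an $N\times N$ matrix. Let $\mu$ be the largest modulus of its
principal minors, and $\mu^*$ that of all its minors. Then there is a real
diagonal matrix $\psi$ such that
$$\Phi\Big(\frac{e^\psi Me^{-\psi}}{2(N+1)}\Big)\le\ln(3\mu),\qquad
\|\psi\|\le2\ln(2(N+1)\mu^*).$$
\end{lemma}
\begin{proof}
We first show, by the method of \cite{Gu,AnOv,StVi}, that
\ekv{ma.1}{\inf_\psi\det(1+N^{-2}|e^\psi Me^{-\psi}|^2)\le e^2\mu^2.}
A polynomial is called stable if it is zero, or does not vanish when all
its variables lie in the open upper half-plane. Stability is preserved by
identifying two variables, by differentiation (Gauss--Lucas), and by
giving a variable a real value (Hurwitz). Let $B=N^{-1/2}M$ and
$$Q_0(x,y)=\det(B^*{\rm diag}(x)B+{\rm diag}(y))
=\sum_{|S|=|S'|}|\det B_{S,S'}|^2\prod_{i\in S}x_i\prod_{i\notin S'}y_i.$$
This polynomial is stable, since the matrix has positive definite
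imaginary part when all $\Im x_i,\Im y_i>0$. Put
$Q_j=(\partial_{x_j}+\partial_{y_j})Q_{j-1}|_{x_j=y_j=0}$. These
polynomials are stable with non-negative coefficients, and
$$Q_N=\sum_S|\det B_{S,S}|^2\le(1+1/N)^N\mu^2.$$
Give positive values to the variables of index $>j$, so that
$Q_{j-1}=c_0+c_1x_j+c_2y_j+c_3x_jy_j$. We claim that $c_0c_3\le c_1c_2$.
Indeed, if $c_0c_3\ne0$, then for every $v>0$ the polynomial
$t\mapsto Q_{j-1}(vt,t/v)$ has real roots, so
$(c_1v+c_2/v)^2\ge4c_0c_3$. It follows that
$$\inf_{t>0}\frac{Q_{j-1}(t/N,t)}t=\frac{c_1}N+c_2+2\sqrt{\frac{c_0c_3}N}
\le\Big(\sqrt{\frac{c_1}N}+\sqrt{c_2}\Big)^2
\le\Big(1+\frac1N\Big)Q_j.$$
By iteration, $\inf Q_0(t/N,t)/(t_1\cdots t_N)\le eQ_N\le e^2\mu^2$. This
is \no{ma.1}, with $t_i=e^{2\psi_i}$.

Now add to $M$ a row and a column of index 0, with corner entry 0 and all
other entries $1/(N\mu^*)$. The new principal minors have modulus $\le1$,
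so $\mu$ is unchanged. Apply \no{ma.1} to the enlarged matrix, and choose
$\psi$ with $\psi_0=0$ for which the determinant is $\le9\mu^2$.
Restriction to the original indices gives the first estimate. The added
entries give $e^{|\psi_i|}/(N\mu^*)\le3(N+1)\mu$, hence the second.
\end{proof}

\begin{lemma}\label{ma2}
Let $T$ be a square matrix and let $b_\pm$ be real diagonal matrices. Then
$t\mapsto\Phi(e^{tb_+}Te^{-tb_-})$ is convex, and
\ekv{ma.2}{\Phi(e^{b_+}Te^{-b_-})\ge\Phi(T)+\tr(b_+\pi_+)-\tr(b_-\pi_-),}
\ekv{ma.3}{\begin{aligned}
\ln\det(1+|e^{b_+}Te^{-b_-}|^2)\ge{}&2\tr(b_+\Pi_+)-2\tr(b_-\Pi_-)\\
&+\sum_{i,j}|\Pi_+(i,j)|^2\big(|b_+(i)-b_+(j)|-1\big),
\end{aligned}}
where $\pi_\pm=\pi_\pm(T)$ and $\Pi_\pm=\Pi_\pm(T)$.
\end{lemma}
\begin{proof}
The logarithm of the norm of each exterior power of $e^{tb_+}Te^{-tb_-}$
is convex in $t$, by the three lines theorem. Since
$\sum_j\ln_+s_j=\max_{k\ge0}\ln(s_1\cdots s_k)$, the convexity of $\Phi$
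follows. Then \no{fu.1} gives \no{ma.2}.

Let $\Pi$ be the orthogonal projection onto the graph of $T$, and put
$W={\rm diag}(2b_-,2b_+)$. Let the indices 1 and 2 refer to the range and
the kernel of $\Pi$. Since
$$\det(e^W)_{11}=\frac{\det(e^{2b_-}+T^*e^{2b_+}T)}{\det(1+T^*T)},$$
the left side of \no{ma.3} equals
$$\ln\det(1+|T|^2)+2\tr(b_+\Pi_+)-2\tr(b_-\Pi_-)+{\cal E},$$
where ${\cal E}=\tr\ln((e^W)_{11})-\tr W_{11}$. Put
$Z=(e^W+t)^{-1}\le1/t$. The formula
$\ln v=\int_0^\infty(\frac1{1+t}-\frac1{v+t})dt$ and Schur's complement
formula give
\begin{align*}
{\cal E}&=\int_0^\infty\tr\big(Z_{11}-((Z^{-1})_{11})^{-1}\big)dt
=\int_0^\infty\tr(Z_{12}Z_{22}^{-1}Z_{21})\,dt\\
&\ge\frac12\int_0^\infty t\,\|[\Pi,Z]\|_{\rm HS}^2\,dt
=\frac12\sum_{i,j}|\Pi(i,j)|^2\int_0^\infty
\Big(\frac1{e^{W_i}+t}-\frac1{e^{W_j}+t}\Big)^2t\,dt.
\end{align*}
With $v=W_i-W_j$, the last integral equals $v\coth(v/2)-2\ge|v|-2$. All
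terms are non-negative, and we keep those of the block $\Pi_+$.
\end{proof}

\section{Sampling the Green kernel}\label{sa}

From now on $\ell=h^{N_0}$, where $N_0=N_0(n,m)$ is fixed in Proposition
\ref{sa2}. Let $x_1,\dots,x_N$ be a maximal $4\ell$-separated subset of
$X$. Its Voronoi cells $X_i$ have volume $\asymp\ell^n$ and diameter
$\cO(\ell)$. A step function is a function that is constant on each cell.
For a continuous function or kernel, $\flat$ denotes the step function or
kernel with the same values at the points $x_i$. With $H=G-E^\ell$, put
$$M=H^\flat.$$
In the natural orthonormal basis of the step functions, $M$ has the matrix
$(|X_i||X_j|)^{1/2}H(x_i,x_j)$, and it vanishes on their orthogonal
complement. Let $\cL\ge C\ln\frac1h$, with $C$ large depending on $s$ and
$N_0$, and put
$$\cS=\sup\{|F(z,q)/F(z,0)|;\ \|q\|_{C^s}\le e^{-\cL}\},\qquad
\theta=\frac1{n+s+2}.$$

\begin{prop}\label{sa1}
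Let $\sqrt h\le\tau\le1$ and let $\phi$ be moderate. There is a real step
function $u$ with mean zero such that
\ekv{sa.1}{\Phi(e^{-3\cL}M_u)\le\ln3+\theta\ln\cS
+(1-\theta)\Phi(\tau G_\phi),}
\ekv{sa.2}{\Phi(e^{-3\cL}M_u)+\|u\|_\infty/h\le C(\Phi(\tau G)+\cL).}
\end{prop}
\begin{proof}
For $1\le k\le N$, put
$$W(y_1,\dots,y_k)=\det(H(y_i,y_j))=\det(H_\phi(y_i,y_j)).$$
By \no{up.3}, $H_\phi=Y'_\phi G_\phi Y_\phi-(EY)_\phi$. The kernels of
$Y$, $Y'$ and $EY=\widetilde GY-(\widetilde G-E)Y$ are $\cO(h^{-C})$ in
$C^2$. They are supported in $d(x,y)\le2\ell$, so this bound survives
conjugation. A derivative of $W$ of order at most one in each $y_i$ is thus
a sum of at most $2^k$ determinants of $k\times k$ matrices
$Z_1G_\phi Z_2+Z_3$, with $\|Z_j\|\le h^{-C}$. Hence
\ekv{sa.3}{|\partial_{y_1}^{\alpha_1}\cdots\partial_{y_k}^{\alpha_k}W|
\le h^{-Ck}\prod_{j\le k}(1+s_j(G_\phi))
\le h^{-C'k}e^{\Phi(\tau G_\phi)},\quad|\alpha_i|\le1.}
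The same argument with $\phi=0$ bounds every $k\times k$ minor of $M$ by
$h^{-Ck}e^{\Phi(\tau G)}$.

Take $k$ distinct grid points, which we label $x_1,\dots,x_k$, and
$q_i\in C_0^\infty(B(x_i,\ell))$. Then $q_iEq_j=0$ for $i\ne j$. So the
coefficient of $t_1\cdots t_k$ in $D(\sum t_iq_i)$ is the same as in
$\det(1+\sum t_iq_iH)$, namely $\int W\prod q_i(y_i)\,dy$. The supports of
the $q_i$ are disjoint, so \no{up.4} and Cauchy's inequalities give
\ekv{sa.4}{\Big|\int W\prod_iq_i(y_i)\,dy\Big|
\le2\cS\prod_i\big(Ce^\cL\|q_i\|_{C^s}\big).}
Write the Dirac mass at $x_i$ as $\sum_{j\ge0}q_{i,j}$, where the $j$th
partial sum is a standard bump of integral one supported in
$B(x_i,2^{-j}\ell)$. Then $\|q_{i,j}\|_{C^s}\le C(2^j/\ell)^{n+s}$,
$\|q_{i,j}\|_1\le2$, and $q_{i,j}$ has mean zero for $j\ge1$. By \no{sa.4}
and \no{sa.3} respectively, $|\int W\prod q_{i,j_i}\,dy|$ is bounded by
each of
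$$\cS\prod_i\big(h^{-C}e^\cL2^{(n+s)j_i}\big),\qquad
e^{\Phi(\tau G_\phi)}\prod_i\big(h^{-C}2^{-j_i}\big).$$
Take the geometric mean with weights $\theta$ and $1-\theta$. It contains
the factors $2^{-\theta j_i}$, so we can sum over the $j_i$ and get
$$|W(x_1,\dots,x_k)|\le e^{2k\cL}\cS^\theta e^{(1-\theta)\Phi(\tau G_\phi)}.$$
For the matrix $e^{-2\cL}M$ we therefore have
$\ln\mu\le\theta\ln\cS+(1-\theta)\Phi(\tau G_\phi)$ and
$\ln\mu\le\ln\mu^*\le\Phi(\tau G)$. Apply Lemma \ref{ma1}, noting that
$2(N+1)\le e^\cL$, and let $u$ be $h\psi$ minus its mean.
\end{proof}

Since $G$ may be exponentially large, $M$ need not be close to $G$ in
norm. Their graphs are close, however, and this will suffice.

\begin{prop}\label{sa2}
Let $N_0$ be large enough. Let $\phi$, $\beta>0$ and $1/\beta$ be
moderate, and put $T=G_\phi\beta$, $T'=M_{\phi^\flat}\beta^\flat$. Then
$$|\Phi(T')-\Phi(T)|+\|\pi_\pm(T')-\pi_\pm(T)\|_{\rm tr}=\cO(h^{2n+2}).$$
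If $\phi=0$ and $\beta=\lambda^m$, where $\lambda(x)$ is bounded below by a
large constant, then also
$$\|\Pi_\pm(T'^{\,2n})-\Pi_\pm(T^{2n})\|_{\rm tr}=\cO(h^{2n+2}).$$
\end{prop}
\begin{proof}
In this proof the exponents $C$ are independent of $N_0$, and
$\varepsilon$ denotes any quantity, or any operator of norm,
$\cO(h^{-C}\ell^{1/2})$. Let $E_1,Y_1,Y_1'$ be the operators of Section
\ref{up} at the scale $h^2$. By \no{up.3},
$$H=Y_1'GY_1+(E_1-E^\ell-E_1Y_1).$$
Sampling the second term gives $E_1-E_1Y_1+\varepsilon$. This follows from
\no{up.1} and Schur's lemma, if we treat $d(x,y)\le C\ell$ and
$d(x,y)\ge C\ell$ separately. Sampling the first term gives
$(Y_1'-\Delta_1)G(Y_1-\Delta_2)$ with $\Delta_j=\varepsilon$. Since
$GY_1=Y_1'G=E_1-G$, we obtain
$$M=(1+\Delta_1)G(1+\Delta_2)+\Delta_3,\qquad\Delta_3=\varepsilon.$$
The kernels of the $\Delta_j$ are supported in $d(x,y)\le3h^2$ and were
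estimated by Schur's lemma, so the estimates survive conjugation by
$e^{\phi/h}$. Also $e^{(\phi^\flat-\phi)/h}$ and $\beta^\flat/\beta$ are
$1+\varepsilon$. Thus
\ekv{sa.5}{T'=(1+\varepsilon)T(1+\varepsilon)+\varepsilon,\qquad
s_j(T')=(1+\varepsilon)s_j(T)+\varepsilon.}
The graph of $T'$ is the image of the graph of $T$ under an operator
$1+\varepsilon$ on $L^2\oplus L^2$. So the graph projections differ by
$\varepsilon$, and so do the $\pi_\pm$, which are smooth functions of
$\Pi_\pm$. By ellipticity, $s_j(T)\le h^{-C}j^{-m/n}$ for $j\ge h^{-C}$.
Since $T'$ has rank $\cO(\ell^{-n})$, \no{sa.5} gives
\ekv{sa.6}{s_j(T)+s_j(T')\le h^{-C}j^{-1/(2n)},\qquad j\ge h^{-C}.}
Only $h^{-C}$ singular values contribute to $\Phi$ and $\pi_\pm$, and the
first claim follows.

In the second case the symbol of $B=T^{-1}=\lambda^{-m}A$ satisfies
$|1+a|\ge\langle\xi/\lambda\rangle^m/C$, since $p_m$ omits the negative
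axis. So $Z=(1+B)^{-1}=T(1+T)^{-1}$ exists and has moderate norm. In other
words, $(v,v')\mapsto v+v'$ maps the graph of $T$ isomorphically onto
$L^2$, with inverse $(1-Z,Z)$. The same then holds for the nearby graph of
$T'$, with $Z'=Z+\varepsilon$. The graph of $T^{2n}$ is the range of
$((1-Z)^{2n},Z^{2n})$, and likewise for $T'$. This operator has a left
inverse of moderate norm, by B\'ezout's identity for the polynomials
$(1-t)^{2n}$ and $t^{2n}$. Hence
$\Pi_\pm(T'^{\,2n})-\Pi_\pm(T^{2n})=\varepsilon$. By \no{sa.6} the $j$th
singular value of this difference is also $\le h^{-C}j^{-2}$, so its trace
norm is $\cO(h^{-C}\ell^{1/4})$.
\end{proof}

\section{Lower bounds for a special potential}\label{lo}

In this section
$$\tau=h^\epsilon,\qquad c=\frac\epsilon{m(n+2)},\qquad\cL=h^{-c},$$
so that $\tau^{1/m}\cL^{n+1}=h^c$. We shall prove:

\begin{prop}\label{lo1}
For every $z\in\Omega$ there is a potential $q_0$ with
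$\|q_0\|_{C^s}\le2e^{-\cL}$ and
$(2\pi h)^n\ln|F(z,q_0)|\ge U(z)-Ch^c$.
\end{prop}

By \no{fu.2}, $\ln|F(\cdot,0)|$ is $\le Ch^{-n}$ in $\Omega'$, and
$\ge-Ch^{-n}$ at a fixed point of $\Omega\setminus\Sigma$. The three
circles theorem gives a point $z'$ with $|z'-z|\le e^{-\cL}$ and
$\ln|F(z',0)|\ge-C\cL h^{-n}$. Now $F(z',q)=F(z,q+z-z')$ and $U$ is
H\"older continuous. So we may replace $z$ by $z'$, and it suffices to show
that
\ekv{lo.1}{(2\pi h)^n\ln(\cS|F(z,0)|)\ge U(z)-Ch^c}
under the assumption $\Phi(\tau G)\le C\cL h^{-n}$.

Let $u$ be given by Proposition \ref{sa1} with $\phi=\phi_\tau$. By
\no{sa.2},
\ekv{lo.2}{\Phi(e^{-3\cL}M_u)\le C\cL h^{-n},\qquad
\|u/h\|_\infty\le h^{-n-1}.}
Thanks to the second bound and Proposition \ref{sa2}, we can replace $T'$
by $T$ on the right sides of \no{ma.2} and \no{ma.3} in what follows, with
errors $\cO(1)$. We first show that, in a weak sense, $du$ is $\cO(\cL)$
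in $L^n$.

\begin{lemma}\label{lo2}
We have $\|u\|_1\le C\cL$. For every moderate vector field $V$ with
$\|V\|_{n'}\le1$, we have $|\int u\dv V\,dx|\le C\cL$.
\end{lemma}
\begin{proof}
Let $\lambda(x)\ge\lambda_0$ be moderate, with $\lambda_0$ a large
constant. Put $\beta=\lambda^m$, $T=G\beta$, $T'=M\beta^\flat$ and
$\Pi_\pm=\Pi_\pm(T^{2n})$. We apply Lemma \ref{fu1} to
$B=(\beta^{-1}A)^{2n}$ and $f(t)=(1+t)^{-1}$. Here
$f(|b|^2)=(1+|a|^{4n})^{-1}\asymp\langle\xi/\lambda\rangle^{-4nm}$. So
with $\rho(x)=h/(C_0\lambda(x))$ and $C_0$ large,
\ekv{lo.3}{\tr\Pi_+\le Ch^{-n}\!\int\lambda^ndx,\qquad
|\Pi_+(x,y)|\ge\rho(x)^{-n}/C\ \hbox{ if }d(x,y)\le\rho(x).}
The identity \no{ro.5} remains valid if $\chi(t)$ is replaced by
$(1+t^{2n})^{-1}$ there and in \no{ro.3}. Let $J_\lambda$ be the resulting
vector field. Then
\ekv{lo.4}{(2\pi h)^nh^{-1}(\Pi_+-\Pi_-)(x,x)
=-2n\dv J_\lambda+\cO(h^{1/2}).}
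As in \no{ro.7}, $J_\lambda=\lambda^{n-1}j(x,1/\lambda)$ with $j$ smooth.
For $a=p_m$ and an even choice of $\vartheta$, the integrand in \no{ro.3}
is odd. Hence $j(x,0)=0$, and
\ekv{lo.5}{|J_\lambda|\le C\lambda_0^{-1}\lambda^{n-1}.}

Apply \no{ma.3} to $T'^{\,2n}$, with $b_-=u/h$ and $b_+=u/h-8n\cL$. The
matrix on the left is $(e^{-4\cL}M_u\beta^\flat)^{2n}$, and
$e^{-\cL}\beta\le1/N$. By Horn's inequality and \no{lo.2}, the left side
is at most $4n\Phi(e^{-3\cL}M_u)+1\le C\cL h^{-n}$. Put
$$\cB_\lambda=\iint_{d(x,y)\le\rho(x)}\lambda(x)^{n-1}
\frac{|u(x)-u(y)|}{\rho(x)^{n+1}}\,dydx.$$
Multiply \no{ma.3} by $h^n$ and use \no{lo.3}, \no{lo.4} and
$\|\Pi_+\|_{\rm HS}^2\le\tr\Pi_+$. We get
\ekv{lo.6}{\cB_\lambda\le C\Big|\int u\dv J_\lambda\,dx\Big|
+C\cL\int\lambda^ndx+\cO(h^{1/2})\|u\|_1.}

Next, for every moderate $V$ with $|V|\le\lambda^{n-1}$,
\ekv{lo.7}{\Big|\int u\dv V\,dx\Big|\le C\cB_\lambda+\cO(h^{1/2})\|u\|_1.}
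To see this, we may assume that $V$ is supported in a chart. Take
$\zeta\in C_0^\infty$ with integral one and small support, and put
$$\widetilde V(y)=\int V(x)\,\zeta\Big(\frac{y-x}{\rho(x)}\Big)
\frac{dx}{\rho(x)^n}.$$
The substitution $x=y-ht$ shows that $\widetilde V-V=\cO(h^{1/2})$ in
$C^1$. Since $\int\nabla\zeta=0$,
$$\int u\dv\widetilde V\,dy=\iint(u(y)-u(x))\,V(x)\cdot
(\nabla\zeta)\Big(\frac{y-x}{\rho(x)}\Big)\frac{dydx}{\rho(x)^{n+1}},$$
and \no{lo.7} follows.

The constants $C$ in \no{lo.5}--\no{lo.7} are independent of $\lambda_0$.
We fix $\lambda_0$ so large that the first term on the right of \no{lo.6}
can be absorbed. Then
\ekv{lo.8}{\cB_\lambda\le C\cL\int\lambda^ndx+\cO(h^{1/2})\|u\|_1.}
Take first $\lambda=\lambda_0$. A mollification $\bar u$ of $u$ at the
scale $\rho$ satisfies $\|d\bar u\|_1+\|u-\bar u\|_1\le C\cB_{\lambda_0}$.
Since $u$ has mean zero, Poincar\'e's inequality gives
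$\|u\|_1\le C\cB_{\lambda_0}$, and then $\|u\|_1\le C\cL$ by \no{lo.8}.

For $V$ as in the lemma, take
$\lambda=(\lambda_0^{2n-2}+|V|^2)^{1/(2n-2)}$ if $n\ge2$, and
$\lambda=\lambda_0$ if $n=1$. Then $|V|\le\lambda^{n-1}$ and
$\int\lambda^ndx\le C$, and we conclude by \no{lo.7} and \no{lo.8}.
\end{proof}

\noindent{\bf Proof of Proposition \ref{lo1}.}
Let $\phi$ be moderate. Apply \no{ma.2} to
$M_{\phi^\flat}\beta[\phi]^\flat$ with
$$b_+=(u-\phi^\flat)/h,\qquad b_-=b_++\ln\beta[\phi]^\flat+3\cL.$$
The left side is $\Phi(e^{-3\cL}M_u)$. On the right we use Propositions
\ref{sa2} and \ref{fu2}, together with \no{fu.3}, \no{ro.6} and
$I_z(\phi)\ge\Upsilon(z)$. This gives
\ekv{lo.9}{\begin{aligned}
&(2\pi h)^n\big(\ln|F(z,0)|+\Phi(e^{-3\cL}M_u)\big)\\
&\qquad\ge U(z)-\int(u-\phi)\dv J[\phi]\,dx-C\cL\tau^{1/m}[\phi]^n.
\end{aligned}}
We would like to take $\phi=u$, but $u$ is not moderate. Instead we average
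over a family of weights for which the integral nearly cancels.

Put $v=\cA u$, which is moderate since $\|u\|_1\le C\cL$. If
$\|V\|_{n'}\le1$, then $\cA^*V$ is moderate and bounded in $L^{n'}$, and
$\int V\cdot dv\,dx=-\int u\dv\cA^*V\,dx$. So Lemma \ref{lo2} gives
$[v]\le C\cL$. Put
$$v_y=v\circ\Theta_y^{-1},\qquad V_y=J[v_y]-\Theta_{y*}J[v].$$
These are moderate, $[v_y]\le C\cL$, and
$\|V_y\|_{n'}\le C\tau\cL^{n-1}$ by \no{ro.9}. By the definitions of $v$
and $\Theta_{y*}$,
$${\bf E}_y\int(u-v_y)\dv(\Theta_{y*}J[v])\,dx
=\int({\bf E}_y(u\circ\Theta_y)-v)\dv J[v]\,dx=0.$$
Lemma \ref{lo2} and H\"older's inequality give
$\int(u-v_y)\dv V_y\,dx=\cO(\tau\cL^n)$. Taking $\phi=v_y$ in \no{lo.9}
and averaging in $y$, we obtain
$$(2\pi h)^n\big(\ln|F(z,0)|+\Phi(e^{-3\cL}M_u)\big)\ge U(z)-Ch^c.$$
By \no{sa.1} and \no{fu.4}, the left side is at most
$$\theta(2\pi h)^n\ln(\cS|F(z,0)|)+(1-\theta)U(z)+Ch^c.$$
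This proves \no{lo.1}.\hfill$\Box$

\section{End of the proof}\label{en}

\noindent{\bf Proof of Theorem \ref{int1}.}
With $C_1$ large, put
$$\Xi(z,q)=U(z)+C_1\epsilon_0-(2\pi h)^n\ln|F(z,q)|.$$
We use Proposition \ref{up1} with $\gamma=8\sqrt{h+\delta}$, and
Proposition \ref{lo1}. For each $z\in\Omega$ they give
\ekv{en.1}{\begin{aligned}
&\Xi(z,q)\ge0&&\hbox{whenever }\|q\|_\infty\le8\sqrt\delta,\\
&\Xi(z,q_0)\le C\epsilon_0&&\hbox{for some $q_0$ with }
\|q_0\|_{C^s}\le2\delta.
\end{aligned}}
Let $\|q\|_\infty\le2\sqrt\delta$. The function
$\zeta\mapsto\Xi(z,q_0+\zeta q)$ is non-negative and superharmonic for
$|\zeta|<3$, and is $\cO(\epsilon_0)$ at 0. By the Riesz decomposition and
Harnack's inequality, on $|\zeta|=1$ it is at most
$$C\epsilon_0+\int\ln\frac3{|\zeta-\zeta'|}\,\mu(d\zeta'),$$
where $\mu$ is a positive measure on $|\zeta'|\le2$ of mass
$\cO(\epsilon_0)$. For $C_2$ large, Jensen's inequality gives
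$$\int_0^{2\pi}\exp\big(2\Xi(z,q_0+e^{it}q)/(C_2\epsilon_0)\big)dt\le C.$$

Let $f(q)=\exp(\Xi(z,q)/(C_2\epsilon_0))$ when
$\|q\|_\infty\le\sqrt\delta$, and $f(q)=0$ otherwise. The law of $q_\omega$
is invariant under multiplication by $e^{it}$, so
${\bf E}f(q_0+\delta q_\omega)^2\le C$. By \no{int.3},
$$\sum_k\frac{|(q_0|e_k)|^2}{\delta^2\sigma_k^2}
\le C\delta^{-2}\|q_0\|_{H^s}^2\le C.$$
Hence the law of $\delta q_\omega$ has a density with respect to that of
$q_0+\delta q_\omega$, and this density is bounded in $L^2$
(Cameron--Martin). By the Cauchy--Schwarz inequality,
${\bf E}f(\delta q_\omega)\le C$, uniformly in $z$.

The potential $q_\omega$ is a Gaussian vector in $H^t\subset L^\infty$ for
$\frac n2<t<s'-\frac n2$. So $\|\delta q_\omega\|_\infty\le\sqrt\delta$
outside an event of probability
$Ce^{-1/(C\delta)}\le Ce^{-\widetilde\epsilon/(C\epsilon_0)}$. Let
$\Gamma_r=\partial\Gamma+D(0,r)$, which has area $\cO(r)$. Jensen's
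inequality for the average over $z\in\Gamma_r$, followed by Markov's
inequality, shows that with probability
$\ge1-Ce^{-\widetilde\epsilon/(C\epsilon_0)}$,
\ekv{en.2}{\int_{\Gamma_r}|\Xi(z,\delta q_\omega)|\,L(dz)
\le Cr\widetilde\epsilon.}
For $\varphi\in C_0^\infty(\Omega)$ we have
\ekv{en.3}{(2\pi h)^n\sum_{z\in\sigma(P_\delta)}\varphi(z)
-\langle\nu,\varphi\rangle
=-\frac1{2\pi}\int\Xi(z,\delta q_\omega)\Delta\varphi(z)\,L(dz).}
The argument for \no{en.2}, with $\Omega$ in place of $\Gamma_r$, shows
that the right side tends to 0 in probability when $\delta=h\to0$. Hence
$\nu\ge0$. The continuity of $\Upsilon$ and its vanishing outside $\Sigma$
were proved in Section \ref{ro}.

Finally, choose $0\le\varphi_-\le1_\Gamma\le\varphi_+\le1$, equal to
$1_\Gamma$ outside $\Gamma_r$, with $\Delta\varphi_\pm=\cO(r^{-2})$. Then
\no{en.2} and \no{en.3} give \no{int.8}.\hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{int5}.}
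It suffices to prove \no{en.1} with the new $\epsilon_0$, for
$z\notin\sigma(P)$ near $\partial\Gamma$. Take $\tau=\sqrt h$ and
$\phi=0$. The first line of \no{en.1} follows from \no{fu.2} and from
\no{up.5} with $\ell=h$.

For the second, apply Proposition \ref{sa1} with $\cL=C\ln(1/\delta)$. The
matrix of $M$ is symmetric, since $H(x_i,x_j)=G(x_i,x_j)$ for $i\ne j$. So
the convex function $t\mapsto\Phi(e^{-3\cL}M_{tu})$ is even, and has its
minimum at $t=0$. The sum $\Phi(\tau G)$ has $\cO(h^{\kappa-n})$ non-zero
terms, so \no{sa.5} gives
$$\Phi(e^{-3\cL}M_u)\ge\Phi(e^{-3\cL}M)\ge\Phi(\tau G)-C\cL h^{\kappa-n}.$$
By \no{sa.1}, $\ln\cS\ge\Phi(\tau G)-C\cL h^{\kappa-n}$, and we conclude
by \no{fu.2}.\hfill$\Box$

\medskip\noindent{\bf Proof of Corollary \ref{int4}.}
Write $h^m(P^0+q_\omega)=P+\delta q_\omega$ with $P=h^mP^0$ and
$\delta=h^m$. The symbol $p=p_m$ is even, so $\nu=p_*(dxd\xi)$. Apply
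Theorem \ref{int1} with $h=1/j$, $\widetilde\epsilon=h^{c/2}$ and
$r=h^{c/4}$. The Borel--Cantelli lemma gives the asymptotics along
$t=j^m$. They hold for all $t$ because the counting function is
monotone.\hfill$\Box$

\begin{thebibliography}{99}
\bibitem{AnOv} N.~Anari, S.~Oveis Gharan, {\it A generalization of
permanent inequalities and applications in counting and optimization,}
arXiv:1702.02937.
\bibitem{Be} N.~Bertoni, {\it A probabilistic Weyl law for quantized tori
with random potentials,} arXiv:2611.36359.
\bibitem{BoSj} W.~Bordeaux Montrieux, J.~Sj\"ostrand, {\it Almost sure
Weyl asymptotics for non-self-adjoint elliptic operators on compact
manifolds,} arXiv:0903.2937.
\bibitem{DiSj} M.~Dimassi, J.~Sj\"ostrand, {\it Spectral asymptotics in
the semi-classical limit,} Cambridge University Press, 1999.
\bibitem{Gu} L.~Gurvits, {\it Van der Waerden/Schrijver--Valiant like
conjectures and stable (aka hyperbolic) homogeneous polynomials: one
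theorem for all,} arXiv:0711.3496.
\bibitem{Ha} M.~Hager, {\it Instabilit\'e spectrale semiclassique
d'op\'erateurs non-autoadjoints II,} Ann. Henri Poincar\'e 7 (2006),
1035--1064.
\bibitem{HaSj} M.~Hager, J.~Sj\"ostrand, {\it Eigenvalue asymptotics for
randomly perturbed non-selfadjoint operators,} Math. Ann. 342 (2008),
177--243.
\bibitem{Sj1} J.~Sj\"ostrand, {\it Eigenvalue distribution for
non-self-adjoint operators with small multiplicative random
perturbations,} Ann. Fac. Sci. Toulouse 18 (2009), 739--795.
\bibitem{Sj2} J.~Sj\"ostrand, {\it Eigenvalue distribution for
non-self-adjoint operators on compact manifolds with small multiplicative
random perturbations,} Ann. Fac. Sci. Toulouse 19 (2010), 277--301;
arXiv:0809.4182.
\bibitem{StVi} D.~Straszak, N.K.~Vishnoi, {\it Real stable polynomials and
matroids: optimization and counting,} arXiv:1611.04548.
\bibitem{WSW} H.-Y.~Wang, F.~Song, Z.~Wang, {\it Amoeba formulation of
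non-Bloch band theory in arbitrary dimensions,} Phys. Rev. X 14 (2024),
021011.
\bibitem{XWDY} M.~Xu, R.~Wang, T.-S.~Deng, W.~Yi, {\it Spectral topology
and non-Bloch band theory for domain-wall systems,} arXiv:2607.22976.
\end{thebibliography}
\end{document}
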